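\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Prop}[theorem]{Proposition}
\newtheorem{Cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand\bbc{{\mathbb C}}
\newcommand\bbn{{\mathbb N}}
\newcommand\bbz{{\mathbb Z}}
\newcommand\Ql{\overline{\mathbb Q}_\ell}
\newcommand\mh{{\mathcal H}}
\newcommand\mb{{\mathcal B}}
\newcommand\md{{\mathcal D}}
\newcommand\fm{{\mathfrak M}}
\newcommand\fn{{\mathfrak N}}
\newcommand\ba{{\mathbf a}}
\newcommand\bb{{\mathbf b}}
\newcommand\bc{{\mathbf c}}
\newcommand\bK{{\mathbf K}}
\newcommand\wh{\widehat}
\newcommand\pH{{}^p\!H}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\IC}{IC}

\begin{document}

\title[The categorification of the whole Ringel-Hall algebra]{The categorification of the whole Ringel-Hall algebra: Cuspidal complexes and canonical bases}
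\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{16G20 (primary), 17B37, 14F20 (secondary).}
\keywords{Hall algebra, cuspidal function, canonical basis, restriction functor, simple perverse sheaf.}

\begin{abstract}
In this paper, we categorify the whole Ringel-Hall algebra of an arbitrary quiver over a finite field. We construct an additive category of $\ell$-adic complexes on the stacks of representations which is closed under induction and restriction, and whose Frobenius-stable indecomposable objects, up to shift, give a basis of the Ringel-Hall algebra by their trace functions. This basis extends Lusztig's canonical basis and has positive structure constants for the multiplication and the comultiplication. The main step lifts the projection onto cuspidal functions to a functor. We also obtain a basis of the whole algebra consisting of trace functions of simple perverse sheaves.
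\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $Q$ be a finite quiver. By counting subrepresentations, Ringel (\cite{Ri}) made the functions on the isomorphism classes of representations of $Q$ over $\mathbb F_q$ into an algebra $\mh$, and Green (\cite{Gr}) found a compatible comultiplication. If $Q$ has no loops, the composition subalgebra of $\mh$ is the positive part of the quantum group of $Q$. It equals $\mh$ only in Dynkin type. Sevenhant and Van den Bergh (\cite{SV}) showed that $\mh$ itself is the positive part of a quantum Borcherds algebra, whose generators are the cuspidal functions. These functions have been counted (\cite{DX}, \cite{BS}, \cite{DHS}), and they have been described explicitly for tame quivers (\cite{He}, \cite{DL}).

Lusztig (\cite{L1}, \cite{L3}) realized the composition subalgebra by a category of semisimple complexes on the stacks $\fm_\alpha=[\mathbb E_\alpha/G_\alpha]$ of representations. His category is closed under the induction and restriction functors, and the trace functions of its simple perverse sheaves form a basis, the canonical basis. The positivity of the structure constants follows from these two facts. The construction also covers the Hall algebra of nilpotent representations of a cyclic quiver (\cite{VV}). For quantum Borcherds algebras, canonical bases were obtained in \cite{L4}, \cite{KS}, \cite{LL} and \cite{Bo} from a quiver with loops. When this is applied to $\mh$, the sheaves live on an auxiliary quiver with infinitely many vertices, and they do not explain the cuspidal functions of $Q$.

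Xiao, Xu and Zhao (\cite{XXZ}) proposed to extend Lusztig's construction to the whole Ringel-Hall algebra on the stacks of $Q$ itself. They considered all mixed Weil complexes and proved the Green formula for semisimple ones (see also \cite{FLX}). Outside Dynkin type, their Grothendieck group has weight spaces of infinite rank. Hence its simple perverse sheaves do not give a basis of $\mh$. Moreover, the restriction of a simple perverse sheaf need not be a sum of external products. It remained to find a category which is closed under both functors and has exactly the size of $\mh$. To our knowledge, no such category was known for a wild quiver.

The main result of this paper, Theorem \ref{main}, provides one for every quiver and every finite field. We construct a set $\mb$ of simple perverse sheaves on the stacks $\fm_\alpha$, and for each $B\in\mb$ an indecomposable complex $\wh B$ with a morphism $\wh B\to B$. For a quiver without loops, Lusztig's sheaves belong to $\mb$ and satisfy $\wh B=B$. The direct sums of shifts of the $\wh B$ form a category $\wh{\mathcal Q}$ such that
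$$
\Ind(\wh{\mathcal Q}\boxtimes\wh{\mathcal Q})\subseteq\wh{\mathcal Q},\qquad
\Res(\wh{\mathcal Q})\subseteq\wh{\mathcal Q}\boxtimes\wh{\mathcal Q},\qquad
\mh=\bigoplus_{B\in\mb^F}\bbc\,\chi(\wh B).
$$
Here $\chi$ is the trace of Frobenius and $\mb^F$ is the set of Frobenius-stable elements. The functions $\chi(\wh B)$ form the canonical basis of a quantum Borcherds algebra, so their structure constants are values at $v=\sqrt q$ of elements of $\bbn[v,v^{-1}]$. The functions $\chi(B)$ form a second basis, related to the first by a unitriangular matrix. The complexes $\wh B$ are bounded above but in general not below, and their traces are absolutely convergent series. Like the isomorphism of \cite{SV}, the set $\mb$ depends on a choice of generators.

The proof rests on Theorem \ref{cuspidal}, which lifts cuspidal functions to complexes killed by all proper restrictions. Such a complex is the limit of the powers of a Deligne-Lusztig type functor. The convergence is governed by Crawley-Boevey's inequalities (\cite{CB}). The functor and its two basic properties are modelled on \cite{GY} and \cite{YD}, and the idea of obtaining a projector as an infinite power comes from link homology (\cite{Ro}, \cite{Ca}). The filtration by induced sheaves which we use is in the spirit of Gunningham's work on reductive Lie algebras (\cite{Gu}).

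The plan of the paper is the following. In Section 2, we recall the known results on cuspidal functions. In Section 3, we recall Lusztig's functors and define the depth of a simple perverse sheaf. In Section 4, we construct the cuspidal complexes and the complexes $\wh B$. In Section 5, we determine the Grothendieck bialgebra attached to a set of generators and identify its basis with a canonical basis. In Section 6, we choose the generators in isotropic dimension vectors. In Section 7, we prove that the trace map is an isomorphism.

\section{A review of Ringel-Hall algebras and cuspidal functions}

Let $k=\mathbb F_q$ and $v_q=\sqrt q$. Let $Q=(Q_0,Q_1,s,t)$ be a finite quiver, possibly with loops and oriented cycles. For $\alpha,\beta\in\bbn Q_0$, set
$$
\langle\alpha,\beta\rangle=\sum_{i\in Q_0}\alpha_i\beta_i-\sum_{h\in Q_1}\alpha_{s(h)}\beta_{t(h)},\qquad
(\alpha,\beta)=\langle\alpha,\beta\rangle+\langle\beta,\alpha\rangle
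$$
and $p(\alpha)=1-\langle\alpha,\alpha\rangle$. Let $\mh_\alpha$ be the space of complex functions on the isomorphism classes of $kQ$-modules of dimension vector $\alpha$, and let $[M]$ be the characteristic function of the class of $M$. The twisted Ringel-Hall algebra is $\mh=\bigoplus_\alpha\mh_\alpha$, with
$$
(fg)(L)=v_q^{\langle\alpha,\beta\rangle}\sum_{N\subseteq L}f(L/N)g(N)
$$
for $f\in\mh_\alpha$, $g\in\mh_\beta$, and
$$
\Delta(f)(M,N)=v_q^{\langle\underline{\dim}M,\underline{\dim}N\rangle}\sum_{[L]}\frac{|\mathrm{Ext}^1(M,N)_L|}{|\Hom(M,N)|}f(L).
$$
By Green's theorem, $\Delta$ is multiplicative for the product
$$
(f\otimes g)(f'\otimes g')=v_q^{(\deg g,\deg f')}ff'\otimes gg'.
$$
All our bialgebras are twisted in this way. The product and $\Delta$ are adjoint for Green's pairing $\sum_{[M]}f(M)g(M)/|\mathrm{Aut}\,M|$.

An element $f$ of a bialgebra is called \emph{cuspidal} if $\Delta f=f\otimes1+1\otimes f$. It is called \emph{decomposable} if it is a sum of products of two elements of nonzero degree. For $\alpha\ne0$, the cuspidal and the decomposable functions give an orthogonal decomposition $\mh_\alpha=\mh_\alpha^{cusp}\oplus\mh_\alpha^{dec}$.

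\begin{theorem}[\cite{SV}, see also {\cite[Section 3.3]{BS}}]\label{SVdB}
Let $\Xi$ be a homogeneous basis of the cuspidal functions. For a vertex $i$ without loops, let $\xi_i\in\Xi$ be the element of degree $i$. Then $\mh$ is generated by $\Xi$, with the defining relations
$$
\xi\xi'=\xi'\xi\quad\text{if }(\deg\xi,\deg\xi')=0,
$$
$$
\sum_{r=0}^{n}(-1)^r\begin{bmatrix}n\\ r\end{bmatrix}_{v_q}\xi_i^r\,\xi\,\xi_i^{n-r}=0\quad\text{if }\xi\ne\xi_i\text{ and }n=1-(i,\deg\xi).
$$
\end{theorem}

The theorem is usually stated for an orthonormal basis. The relations are linear in the generators other than the $\xi_i$, so any basis can be used.

Let $\Sigma$ be the set of nonzero $\alpha\in\bbn Q_0$ such that $(\beta,\alpha-\beta)\le-2$ whenever $0<\beta<\alpha$. By \cite[Theorem 5.6]{CB}, this is Crawley-Boevey's set $\Sigma_0$. We call $\alpha\in\Sigma$ real, isotropic or hyperbolic if $(\alpha,\alpha)$ is positive, zero or negative, respectively.

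\begin{lemma}\label{sigma}
Let $\alpha\in\Sigma$.
\begin{enumerate}
\item If $\alpha=\beta_1+\dots+\beta_r$ with $r\ge2$ and all $\beta_s\ne0$, then $p(\alpha)>\sum_sp(\beta_s)$.
\item Either $\alpha$ is a vertex without loops, or $(\alpha,\beta)\le0$ for all $\beta\in\bbn Q_0$.
\item If $\alpha$ is isotropic, then its support is an extended Dynkin quiver, possibly the Jordan quiver, and $\alpha$ is the minimal imaginary root.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $p(\alpha)-\sum_sp(\beta_s)=1-r-\frac12\sum_s(\beta_s,\alpha-\beta_s)\ge1$, which is (1). Part (2) is clear if $\alpha$ is a vertex. Otherwise, $(\alpha,i)=(\alpha-i,i)+(i,i)\le0$ if $\alpha_i>0$, and $(\alpha,i)\le0$ trivially if $\alpha_i=0$. In (3), the support is connected by the definition of $\Sigma$, and $(\alpha,i)=0$ on it by (2). Hence it is extended Dynkin and $\alpha$ is a multiple of the minimal imaginary root $\delta$. Since $(\delta,\alpha-\delta)=0$, we get $\alpha=\delta$.
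\end{proof}

\begin{theorem}\label{count}
\begin{enumerate}
\item \cite[Theorem 1.2 and Section 1.3]{DHS} If $\mh_\alpha^{cusp}\ne0$, then $\alpha$ belongs to $\Sigma$ or is a multiple of an isotropic element of $\Sigma$.
\item \cite{HX}, \cite[Section 1.2]{BS} If $\delta\in\Sigma$ is isotropic, then $\dim\mh_{n\delta}^{cusp}$ is the number of closed points of $\mathbb A^1_k$ whose degree divides $n$.
\end{enumerate}
\end{theorem}

\section{Lusztig's functors and the depth of simple perverse sheaves}

Let $\mathbb K=\overline k$, let $F$ be the Frobenius map and fix an isomorphism $\Ql\cong\bbc$, by which weights are measured. Let $\fm_\alpha=[\mathbb E_\alpha/G_\alpha]$ be the stack of $\mathbb KQ$-modules of dimension vector $\alpha$. It is smooth of dimension $-\langle\alpha,\alpha\rangle$. For a sequence $\ba=(\alpha_1,\dots,\alpha_r)$ of nonzero dimension vectors, set $\fm_\ba=\prod_s\fm_{\alpha_s}$ and $|\ba|=r$. We refer to \cite{BBD}, \cite{LO} and \cite{Su2} for complexes and weights on these stacks.

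By a \emph{simple sheaf} we mean a simple perverse sheaf over $\mathbb K$ which comes from a pure perverse sheaf over a finite extension of $k$. An example is the intersection complex $\IC(M)$ of the orbit of a module $M$. Let $\md^b(\fm_\ba)$ be the triangulated category generated by the simple sheaves. The \emph{constituents} of a complex are the composition factors of its perverse cohomology sheaves, and its \emph{length} is their number. A complex is \emph{semisimple} if it is a finite direct sum of shifts of simple sheaves. Pure complexes are semisimple.

A Weil complex is a complex $A$ with an isomorphism $F^*A\cong A$, and $\chi(A)$ denotes its trace function. Write $A\{n\}=A[n](n/2)$, with the half twist chosen so that $\chi(A\{-1\})=v_q\chi(A)$. Let $D$ be the Verdier duality.

Let $\fn_{\alpha,\beta}$ be the stack of pairs $N\subseteq L$ with $\underline{\dim}L/N=\alpha$ and $\underline{\dim}N=\beta$. Consider the diagram
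$$
\fm_\alpha\times\fm_\beta\xleftarrow{\ \kappa\ }\fn_{\alpha,\beta}\xrightarrow{\ \pi\ }\fm_{\alpha+\beta}.
$$
The map $\pi$ is projective and $\kappa$ is a vector bundle stack of rank $-\langle\alpha,\beta\rangle$. Lusztig's functors are
$$
\Ind_{\alpha,\beta}=\pi_!\kappa^*\{-\langle\alpha,\beta\rangle\},\qquad
\Res_{\alpha,\beta}=\kappa_!\pi^*\{-\langle\alpha,\beta\rangle\}.
$$
We write $A*A'=\Ind(A\boxtimes A')$. The maps for $(\beta,\alpha)$ are denoted by $\kappa',\pi'$, and the exchange of the two factors is omitted from the notation.

These functors can be applied to some of the factors of a product. A \emph{refinement} $\bb$ of $\ba$ is obtained by replacing each entry of $\ba$ with a block of nonzero vectors having that sum. An \emph{$\ba$-permutation} of $\bb$ is a permutation preserving these blocks. By iteration, we obtain functors $\Ind^\ba_\bb$ and $\Res^\ba_\bb$ between $\md^b(\fm_\bb)$ and $\md^b(\fm_\ba)$. They are transitive and have finite cohomological amplitude.

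\begin{theorem}[\cite{L3}, \cite{Br}, \cite{XXZ}, \cite{FLX}]\label{functors}
\begin{enumerate}
\item The functor $\Res$ is left adjoint to $\Ind$. On trace functions they induce the comultiplication and the multiplication of $\mh$.
\item We have $D\Ind\cong\Ind D$ and $\kappa_!\pi^*\cong\kappa'_*\pi'^!$. Hence $D\Res_{\alpha,\beta}D\cong\Res_{\beta,\alpha}\{(\alpha,\beta)\}$.
\item Both functors preserve upper and lower bounds for weights, and hence semisimplicity. If $B$ is pure and perverse, then $\pH^0(\Ind B\{n\})\cong\pH^0(\Ind B\{-n\})$, compatibly with $F$.
\item Let $\alpha+\beta=\alpha'+\beta'$. For any complex $A$, the complex $\Res_{\alpha',\beta'}\Ind_{\alpha,\beta}A$ is an iterated extension of the complexes
$$
(\Ind_{\alpha_1,\beta_1}\times\Ind_{\alpha_2,\beta_2})(\Res_{\alpha_1,\alpha_2}\times\Res_{\beta_1,\beta_2})A\,\{-(\alpha_2,\beta_1)\},
$$
where $\alpha=\alpha_1+\alpha_2$, $\beta=\beta_1+\beta_2$, $\alpha'=\alpha_1+\beta_1$ and $\beta'=\alpha_2+\beta_2$. If $A$ is pure, these extensions split over $\mathbb K$.
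\end{enumerate}
\end{theorem}

Part (2) is Braden's theorem (see also \cite{DG}), and the last assertion of (3) is the relative hard Lefschetz theorem. Part (4) is usually stated for semisimple complexes, so we recall why it holds in general. The fibre product of $\fn_{\alpha,\beta}$ and $\fn_{\alpha',\beta'}$ classifies modules $L$ with two submodules $N,N'$. Stratify it by $\beta_2=\underline{\dim}(N\cap N')$. A point of a stratum gives four short exact sequences with middle terms $N$, $N'$, $L/N$, $L/N'$. The map to the stack of such quadruples forgets only the matrix blocks from $L/(N+N')$ to $N\cap N'$. It is therefore an affine bundle stack of rank $-\langle\alpha_1,\beta_2\rangle$, and contributes $\{2\langle\alpha_1,\beta_2\rangle\}$. Base change now gives (4).

Let $\bb$ and $\bc$ be refinements of $\ba$. By iterating (4), $\Res^\ba_\bc\Ind^\ba_\bb A$ is an iterated extension of shifts of the complexes
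\begin{equation}\label{mackey}
\Ind^\bc_{w\mathbf m}\,w\,\Res^\bb_{\mathbf m}A,
\end{equation}
where $\mathbf m$ refines $\bb$, $w$ is an $\ba$-permutation and $w\mathbf m$ refines $\bc$.

Let $B$ be a simple sheaf on $\fm_\ba$. Its \emph{depth} $\dep B$ is the largest $|\bb|$ such that $B$ is a constituent of $\Ind^\ba_\bb P$ for some simple sheaf $P$. A pair $(\bb,P)$ attaining this maximum is a \emph{source} of $B$. We call $B$ \emph{primitive} if $\dep B=|\ba|$. By transitivity, the sheaf $P$ in a source is primitive.

\begin{lemma}\label{depth}
The constituents of any induction or restriction of a simple sheaf $B$ have depth at least $\dep B$. Moreover, $\dep(B\boxtimes B')=\dep B+\dep B'$.
\end{lemma}
\begin{proof}
For induction, use transitivity. For restriction, apply \eqref{mackey} to a source of $B$. If $B$ is a summand of $\Ind^\ba_\bb A$, then the inclusion factors through the unit $B\to\Ind^\ba_\bb\Res^\ba_\bb B$, so the unit splits. Hence $\dep B$ is the largest $|\bb|$ such that $B$ is a constituent of $\Ind^\ba_\bb\Res^\ba_\bb B$. These functors commute with external products, which gives the last assertion.
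\end{proof}

Fix $r$. For semisimple complexes whose constituents have depth at least $r$, let $\overline{\Hom}$ be the quotient of $\Hom$ by the morphisms which factor through a semisimple complex with all constituents of depth greater than $r$. By Lemma \ref{depth}, the adjunction preserves these morphisms in both directions. Hence
\begin{equation}\label{adj}
\overline{\Hom}(\Res A,A')\cong\overline{\Hom}(A,\Ind A').
\end{equation}
If $B$ is simple of depth $r$, then $\overline{\Hom}(B,B)=\bbc$ by the Krull-Schmidt theorem.

\begin{lemma}\label{source}
Let $B,B'$ be simple sheaves of depth $r$ on $\fm_\ba$, with sources $(\bb,P)$ and $(\bc,P')$.
\begin{enumerate}
\item $\overline{\Hom}(B,B'[n])=0$ for all $n$, unless $\bc$ is an $\ba$-permutation of $\bb$.
\item Some $\ba$-permutation of $P$ is a constituent of $\Res^\ba_\bb B$. Any two sources of $B$ differ by an $\ba$-permutation.
\end{enumerate}
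\end{lemma}
\begin{proof}
By \eqref{mackey}, a constituent of depth $r$ of $\Res^\ba_\bc\Ind^\ba_\bb P$ has the form $wP$ with $w\bb=\bc$. So the same holds for $\Res^\ba_\bc B$. If $\overline{\Hom}(B,B'[n])\ne0$, then \eqref{adj} shows that $\Res^\ba_\bc B$ does have a constituent of depth $r$. This proves (1). Now take $B'=B$. Such a constituent exists, and it is a permutation of both $P$ and $P'$. This proves (2).
\end{proof}

\section{The construction of cuspidal complexes}

A complex $\Omega$ on a product of two stacks is the kernel of the functor $A\mapsto pr_{2!}(pr_1^*A\otimes\Omega)$. We also apply this functor in the presence of further factors. Let $\gamma\ne0$ and let $d:\fm_\gamma\to\fm_\gamma\times\fm_\gamma$ be the diagonal. The identity functor has kernel $d_!\Ql$. Let $U_\gamma$ be the functor with kernel $d_*\Ql[-1]$. The following lemma is the analogue for quivers of \cite[Proposition 5.1 and Theorem 5.2]{YD}. Everything in it is defined over $k$.

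\begin{lemma}\label{U}
Let $(\alpha,\beta)$ run over the pairs of nonzero vectors with sum $\gamma$.
\begin{enumerate}
\item $\Res_{\alpha,\beta}U_\gamma\cong U_\alpha U_\beta\Res_{\beta,\alpha}\{(\alpha,\beta)\}[1]$.
\item There is a natural morphism $A\to U_\gamma A$ whose cone is an iterated extension of the complexes $\Ind_{\beta,\alpha}U_\beta\Res_{\alpha,\beta}A\,\{(\alpha,\beta)\}[1]$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Braden's theorem and base change, the kernel of $\kappa_!\pi^*U_\gamma$ is
$$
(1\times\kappa')_*(1\times\pi')^!d_*\Ql[-1]\cong(\pi',\kappa')_*\pi'^!\Ql[-1].
$$
The stacks $\fn_{\beta,\alpha}$ and $\fm_\gamma$ are smooth and their dimensions differ by $\langle\alpha,\beta\rangle$. Hence $\pi'^!\Ql=\Ql\{2\langle\alpha,\beta\rangle\}$. On the other hand, $\kappa'$ is smooth and $\pi'$ is proper, so the kernel of $U_\alpha U_\beta\kappa'_!\pi'^*$ is
$$
(\pi'\times1)_!(\kappa'\times1)^*(d\times d)_*\Ql[-2]\cong(\pi',\kappa')_*\Ql[-2].
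$$
Thus $\kappa_!\pi^*U_\gamma\cong U_\alpha U_\beta\kappa'_!\pi'^*\{2\langle\alpha,\beta\rangle\}[1]$, which is (1).

(2) Let $V=\mathbb K^\gamma$ and let $\mathbb H_\gamma$ be the variety of triples $(x,y,f)$, where $x,y\in\mathbb E_\gamma$ and $f$ is a graded endomorphism of $V$ with $fx=yf$. Set $\mathfrak H_\gamma=[\mathbb H_\gamma/G_\gamma^2]$ and let $\rho:\mathfrak H_\gamma\to\fm_\gamma^2$ be the projection. The open substack where $f$ is invertible is $\fm_\gamma$, and $\rho$ restricts to $d$ on it. Let $\mathcal J_\gamma$ be the $*$-extension of the constant sheaf from this open substack. The scaling of $f$ contracts $\mathfrak H_\gamma$ to the zero section $o$. By the contraction principle,
$$
o^*\mathcal J_\gamma\cong\rho_*\mathcal J_\gamma=d_*\Ql,\qquad \rho_!\mathcal J_\gamma\cong o^!\mathcal J_\gamma=0.
$$
Hence $\rho_!(\mathcal J_\gamma|_{f\ne0})\cong d_*\Ql[-1]$. Stratify the locus $f\neq0$ by $\alpha=\underline{\dim}\,\mathrm{Im}f$. The open stratum gives a morphism $d_!\Ql\to d_*\Ql[-1]$. Its cone is an iterated extension of the complexes $\rho_!(\mathcal J_\gamma|_{\mathfrak Z_\alpha})$ for $0<\alpha<\gamma$, where the stratum is
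$$
\mathfrak Z_\alpha=\fn_{\alpha,\beta}\times_{\fm_\alpha}\fn_{\beta,\alpha}.
$$
Let $\sigma:\mathfrak Z_\alpha\to\fm_\beta^2$ send $f$ to $(\mathrm{Ker}f,\mathrm{Coker}f)$. We claim that $\mathcal J_\gamma|_{\mathfrak Z_\alpha}\cong\sigma^*d_*\Ql$.

Write $V=\mathbb K^\alpha\oplus\mathbb K^\beta$ and let $\mathbb S\subseteq\mathbb H_\gamma$ be the locus where $f$ has the form $\mathrm{diag}(1,g)$. In blocks, the equation $fx=yf$ reads
$$
x_{11}=y_{11},\qquad x_{12}=y_{12}g,\qquad y_{21}=gx_{21},\qquad gx_{22}=y_{22}g.
$$
So $\mathbb S$ is the product of $\mathbb H_\beta$ and an affine space. Let $L=G_\alpha\times G_\beta^2$. Then $[\mathbb S/L]\to\mathfrak H_\beta$ is smooth. The map $[\mathbb S/L]\to\mathfrak H_\gamma$ is also smooth, because the matrices $\mathrm{diag}(1,g)$ are transversal to the $G_\gamma^2$-orbits of endomorphisms. By smooth base change, $\mathcal J_\gamma$ and $\mathcal J_\beta$ have the same pull-back to $[\mathbb S/L]$. Restricting to $\mathbb S_0=\{g=0\}$, we obtain the claim after pull-back to $[\mathbb S_0/L]$. Now $\mathfrak Z_\alpha=[\mathbb S_0/H]$, where $H$ is the stabilizer of $\mathrm{diag}(1,0)$. This is the semidirect product of $L$ and a connected unipotent group. Hence the pull-back is fully faithful, and the claim follows.

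By base change, $\rho_!\sigma^*d_*\Ql$ is the kernel of $\pi'_!\kappa'^*U_\beta\kappa_!\pi^*[1]$. This proves (2).
\end{proof}

By (2) and induction on $\gamma$, the functor $U_\gamma$ preserves $\md^b$. Set $T_\gamma=DU_\gamma D$, and let $T=T_\ba$ be the composition of these functors in all the factors of $\fm_\ba$. Functors given by kernels in different factors commute. By Theorem \ref{functors}(2), the same holds for the functors $T_\gamma$, $\Ind$ and $\Res$.

Dualizing Lemma \ref{U}(2), we get a morphism $T_\gamma A\to A$ whose fibre is an iterated extension of the complexes $\Ind_{\beta,\alpha}T_\beta\Res_{\beta,\alpha}A[-1]$. Up to sign, this is the recursion for the antipode. By induction, the fibre of $T_\ba A\to A$ is an iterated extension of the complexes
\begin{equation}\label{T1}
\Ind^\ba_\bb\Res^\ba_\bb A\,[\,|\ba|-|\bb|\,],\qquad\bb\ne\ba.
\end{equation}
Next, note that $-(\alpha,\beta)-1=p(\alpha+\beta)-p(\alpha)-p(\beta)$. Set $p(\ba)=\sum_sp(\alpha_s)$. Dualizing and iterating Lemma \ref{U}(1), we get, up to a Tate twist,
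\begin{equation}\label{T2}
\Res^\ba_\bb T_\ba\cong T_\bb\Res^\ba_{\bb^\circ}[\,p(\ba)-p(\bb)\,].
\end{equation}
Here $\bb^\circ$ is obtained by reversing each block of $\bb$, and $\fm_{\bb^\circ}$ is identified with $\fm_\bb$. Let $m(\bb)$ be the maximum of $p$ on the refinements of $\bb$, including $\bb$ itself.

\begin{lemma}\label{growth}
For $A\in\md^b(\fm_\ba)$, there is a constant $c$ such that the following hold for all $n\ge1$.
\begin{enumerate}
\item The constituents of $T^nA$ lie in a finite set independent of $n$, and the length of $T^nA$ is at most $cn^c$.
\item For every refinement $\bb$ of $\ba$, the complex $\Res^\ba_\bb T^nA$ lies in perverse degrees at most $n(m(\bb)-p(\ba))+c$.
\end{enumerate}
\end{lemma}
\begin{proof}
There are finitely many refinements, so we may assume the lemma for all refinements $\bb\ne\ba$. For such $\bb$, \eqref{T2} gives
$$
\Res^\ba_\bb T^nA\cong T_\bb^nA'\,[\,n(p(\ba)-p(\bb))\,],
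$$
where $A'$ is $\Res^\ba_\bb A$ or $\Res^\ba_{\bb^\circ}A$ according to the parity of $n$. Hence these complexes satisfy (2) and the bounds in (1). By \eqref{T1}, $T^nA$ is an iterated extension of $A$ and the complexes $\Ind^\ba_\bb\Res^\ba_\bb T^sA[\,|\ba|-|\bb|\,]$ with $0\le s<n$ and $\bb\ne\ba$. This gives (1). It also gives (2) for $\bb=\ba$, because $\Ind$ has finite amplitude, $m(\bb)\le m(\ba)$ and $p(\ba)\le m(\ba)$.
\end{proof}

Let $\md^-(\fm_\ba)$ be the left completion of $\md^b(\fm_\ba)$, with its usual enhancement, for the perverse $t$-structure. Its objects are the bounded above complexes, each regarded as the compatible system of its truncations. Idempotents split in $\md^-$, and a tower whose truncations stabilize has a limit there. Having finite amplitude, $\Ind$ and $\Res$ extend to $\md^-$, together with the adjunction and \eqref{mackey}.

We call a Weil complex $Y\in\md^-$ \emph{moderate} if it has finitely many constituents up to isomorphism, and there is $c$ such that $\pH^{-n}Y$ has length at most $cn^c$ and weights at most $c-n$ for all $n\ge1$. Then $\chi(\pH^{-n}Y)=O(n^cq^{-n/2})$, so
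$$
\chi(Y)=\sum_n(-1)^n\chi(\pH^nY)
$$
converges absolutely. It is a linear combination of the trace functions of the $F$-stable constituents of $Y$. The functors $\Ind$, $\Res$ and $\boxtimes$ preserve moderate complexes. Passing to the limit over truncations, we see that they still commute with $\chi$.

\begin{theorem}\label{cuspidal}
Suppose that all entries of $\ba$ belong to $\Sigma$, and let $A\in\md^b(\fm_\ba)$. Then the tower $\cdots\to T^2A\to TA\to A$ has a limit $T^\infty A$ in $\md^-(\fm_\ba)$, with the following properties.
\begin{enumerate}
\item $\Res^\ba_\bb T^\infty A=0$ for all $\bb\ne\ba$.
\item The constituents of the cone of $T^\infty A\to A$ have depth greater than $|\ba|$.
\item If $A$ is a mixed Weil complex, then $T^\infty A$ is moderate. If moreover $\ba=(\alpha)$, then $\chi(T^\infty A)$ is the orthogonal projection of $\chi(A)$ to $\mh^{cusp}_\alpha$.
\end{enumerate}
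In particular, every cuspidal function of degree $\alpha\in\Sigma$ is the trace function of a complex whose proper restrictions vanish.
\end{theorem}
\begin{proof}
By Lemma \ref{sigma}(1), $m(\bb)\le p(\ba)-1$ for $\bb\ne\ba$. So $\Res^\ba_\bb T^nA$ lies in degrees at most $c-n$. By \eqref{T1}, so does the fibre of $T^{n+1}A\to T^nA$, after enlarging $c$. Hence the limit exists and (1) holds. Part (2) follows from \eqref{T1}.

If $A$ has weights at most $w$, then so has every $T^nA$, by \eqref{T1}. The complexes $T^\infty A$ and $T^nA$ have the same perverse cohomology in degrees greater than $c-n$. So Lemma \ref{growth}(1) shows that $T^\infty A$ is moderate. The remaining cohomology sheaves of $T^nA$ have polynomially bounded total length and weights at most $w+c-n$. Hence $\chi(T^nA)$ tends to $\chi(T^\infty A)$. For $\ba=(\alpha)$, the function $\chi(T^nA)-\chi(A)$ is decomposable by \eqref{T1}, and $\chi(T^\infty A)$ is cuspidal by (1). This proves (3). Finally, every function is the trace function of a direct sum of constant sheaves on orbits with rescaled Weil structures.
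\end{proof}

For example, let $Q$ be the Kronecker quiver and let $R_x$, $x\in\mathbb P^1(k)$, be the indecomposable modules of dimension vector $(1,1)$. Then
$$
\chi(T^\infty\IC(R_x))=v_q\Big([R_x]-\frac1{q+1}\sum_{y\in\mathbb P^1(k)}[R_y]\Big).
$$
The same formula holds over every extension of $k$, so the denominator shows that this complex is unbounded.

We now extend the construction to sheaves of larger depth. Let $\mathcal C^r\subseteq\md^-(\fm_\ba)$ consist of the complexes killed by all $\Res^\ba_\bb$ with $|\bb|>r$. Let $\mathcal N^r$ consist of the complexes whose constituents have depth greater than $r$. Both classes are preserved by $\Ind$ and $\Res$, by \eqref{mackey} and Lemma \ref{depth}. Moreover,
\begin{equation}\label{orth}
\Hom(Y,Z)=0\qquad\text{for }Y\in\mathcal C^r,\ Z\in\mathcal N^r.
\end{equation}
Indeed, by truncation it is enough to treat a shift $Z$ of a simple sheaf. Then $Z$ is a summand of an induction from some $\bb$ with $|\bb|>r$, and we use the adjunction. In particular, $\mathcal C^r\cap\mathcal N^r=0$.

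\begin{Cor}\label{primitive}
Let $B$ be a simple Weil sheaf on $\fm_\alpha$ with $\alpha\in\Sigma$. If $\chi(B)$ is not decomposable, then $B$ is primitive.
\end{Cor}
\begin{proof}
If $B$ is not primitive, then $T^\infty B\in\mathcal C^1\cap\mathcal N^1=0$. Apply Theorem \ref{cuspidal}(3).
\end{proof}

Let $\mathcal S^r$ be the class of semisimple complexes such that every constituent either has depth greater than $r$, or has depth $r$ and a source $(\bb,P)$ with all entries of $\bb$ in $\Sigma$. By \eqref{mackey}, it is preserved by $\Ind$ and $\Res$.

\begin{Prop}\label{hat}
For $A\in\mathcal S^r$, there is a morphism $\wh A\to A$ with $\wh A\in\mathcal C^r$ and with cone in $\mathcal N^r$. It is unique up to a unique isomorphism.
\begin{enumerate}
\item $A\mapsto\wh A$ is an additive functor which kills the simple sheaves of depth greater than $r$. It commutes with shifts, $F^*$, $\Ind$, $\Res$ and external products.
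\item If $A$ is a pure Weil complex, then $\wh A$ is moderate.
\item If $B$ is simple of depth $r$, then $\wh B$ is indecomposable. The sheaf $B$ occurs in it once, in degree $0$, and all other constituents have greater depth.
\end{enumerate}
\end{Prop}
\begin{proof}
By \eqref{orth}, such an object $\wh A$ represents $\Hom(-,A)$ on $\mathcal C^r$. This gives uniqueness and functoriality. If $A\in\mathcal N^r$, take $\wh A=0$. If $(\bb,P)$ is a source of length $r$ with entries in $\Sigma$, then $\Ind^\ba_\bb T^\infty P\to\Ind^\ba_\bb P$ has the required properties, by Theorem \ref{cuspidal}. An idempotent of the target lifts uniquely to an idempotent of $\Ind^\ba_\bb T^\infty P$. Splitting it, we obtain $\wh A$ for every summand $A$ of $\Ind^\ba_\bb P$. This proves existence.

Part (1) follows from uniqueness. For external products, use $\mathcal C^r\boxtimes\mathcal C^s\subseteq\mathcal C^{r+s}$ and the additivity of depth. Part (2) may be checked over a finite extension of $k$, and it holds for $\Ind^\ba_\bb P$. A pure Weil complex has, over such an extension, a filtration by shifts of simple Weil sheaves which splits over $\mathbb K$. An additive functor preserves such filtrations. So (2) passes to the constituents of $\Ind^\ba_\bb P$, and then to $A$.

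The assertion on constituents in (3) holds by definition. If $\wh B$ is a direct sum of two complexes, then one of them lies in $\mathcal C^r\cap\mathcal N^r=0$.
\end{proof}

For a simple sheaf $B$, the notation $\wh B$ always refers to $r=\dep B$.

\section{The Grothendieck bialgebra and its canonical basis}

Let $\{P_x\}_{x\in X}$ be a set of pairwise non-isomorphic primitive sheaves, where $P_x$ lives on $\fm_{\alpha_x}$ and $\alpha_x\in\Sigma$. We assume that $F^*$ permutes this set. Its orbits are finite. Let $\mb=\mb(X)$ be the set of the constituents of depth exactly $r$ of the monomials $P_{x_1}*\cdots*P_{x_r}$, for all $r\ge0$. By Lemmas \ref{depth} and \ref{source}, an element of $\mb$ determines the multiset $\{x_1,\dots,x_r\}$.

Let $\bK$ be the free $\bbz[v,v^{-1}]$-module with basis $\mb$, where $v$ stands for $\{-1\}$. Define $BB'$ to be the class of $B*B'$ with the constituents of depth greater than $\dep B+\dep B'$ omitted. Define $\Delta B$ to be the class of $\bigoplus\Res_{\alpha,\beta}B$ with the constituents of depth greater than $\dep B$ omitted. When Theorem \ref{functors}(4) is applied to a monomial, the terms containing a proper restriction of some $P_x$ are omitted, and the others are external products of monomials. Hence $\Delta B\in\bK\otimes\bK$. By Theorem \ref{functors}(4) and Lemma \ref{depth}, $\bK$ is a bialgebra graded by $\bbn X$, in which the $P_x$ are cuspidal. Its structure constants lie in $\bbn[v,v^{-1}]$.

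We also need the version with Frobenius, as in \cite[Chapters 11 and 12]{L3}. Let $\mb^F$ be the set of $F$-stable elements of $\mb$, each with a Weil structure of weight $0$. This structure is unique up to a \emph{phase}, that is, a complex number of absolute value $1$. Let $\bK^F$ be the free $\bbc[v,v^{-1}]$-module with basis $\mb^F$. For a pure Weil complex $A$ of weight $0$, we replace the multiplicity of $v^nB$ in $A$ by the trace of $F$ on $\Hom(B,\pH^0(A\{n\}))$. The constituents which are not $F$-stable are permuted without fixed points. So they contribute nothing to traces, even after an additive functor commuting with $F^*$ is applied. Hence the same definitions make $\bK^F$ a bialgebra.

Let $\wh{\mathcal Q}=\wh{\mathcal Q}(X)$ be the category of finite direct sums of shifts of the complexes $\wh B$, $B\in\mb$.

\begin{Prop}\label{closed}
The category $\wh{\mathcal Q}$ is closed under $*$, and the restrictions of its objects are direct sums of external products of its objects. Its split Grothendieck group is the bialgebra $\bK$. The map
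$$
\wh\chi:\bK^F\to\mh,\qquad v\mapsto v_q,\quad B\mapsto\chi(\wh B),
$$
is a homomorphism of bialgebras.
\end{Prop}
\begin{proof}
Apply the functor of Proposition \ref{hat} to the decompositions of $B*B'$ and $\Res B$. It kills exactly the omitted constituents. By Proposition \ref{hat}(3), the multiplicities of the $\wh B[n]$ in an object are determined by its perverse cohomology. Taking traces gives the last assertion.
\end{proof}

To determine $\bK^F$, we may assume that $X$ is finite, since everything is a union over the finite $F$-stable subsets. Then there are finitely many elements of $\mb$ of each depth. Let the bar involution of $\bK$ or $\bK^F$ fix the constants and the basis, and send $v$ to $v^{-1}$. It is multiplicative by Theorem \ref{functors}(3).

For simple sheaves $B,B'$ of the same depth on the same stack $\fm_\ba$, set
$$
(B\mid B')=\sum_n\dim\overline{\Hom}(B,B'\{n\})\,v^{-n}.
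$$
Set $(B\mid B')=0$ in all other cases. This defines bilinear forms on $\bK$ and, through external products, on $\bK\otimes\bK$. For $\bK^F$, replace the dimension by the trace of the inverse of the natural action of $F$ on morphisms. Extend the form linearly in the first variable, and with complex conjugation of the constants in the second. We do not claim that these forms are symmetric. In both cases,
\begin{equation}\label{hopf}
(z\mid z'z'')=(\Delta z\mid z'\otimes z''),\qquad (B\mid B')\in\delta_{B,B'}+v^{-1}\bbc[[v^{-1}]].
\end{equation}
The first formula follows from \eqref{adj} and the bar invariance of a product of basis elements. For $\bK^F$, we also use that the eigenvalues of $F$ on multiplicity spaces are phases. The second formula holds because perverse sheaves have no negative extensions.

Let $z=\sum_Bz_BB\ne0$ with $z_B=a_Bv^N+(\text{lower terms})\in\bbc((v^{-1}))$ and not all $a_B$ zero. Then
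\begin{equation}\label{norm}
(z\mid z)=\Big(\sum_B|a_B|^2\Big)v^{2N}+(\text{lower terms})\ne0.
\end{equation}
Together with \eqref{hopf}, this gives the following lemma.

\begin{lemma}\label{zero}
An element of $\bK$ or $\bK^F$ which is both cuspidal and decomposable is zero. The same holds after extending the scalars to $\bbc(v)$.
\end{lemma}

Fix a partition of $X$ into $F$-stable subsets, called \emph{colours}, such that elements with the same dimension vector have the same colour. We require each colour $c$ to be of one of three kinds. It is real if it is a single element with real dimension vector. It is isotropic if $(\alpha_x,\alpha_y)=0$ for all $x,y\in c$, and hyperbolic if $(\alpha_x,\alpha_y)<0$ for all $x,y\in c$. The partition by dimension vectors is an example. Set $\mb_c=\mb(c)$, and let $\bK_c\subseteq\bK$ and $\bK_c^F\subseteq\bK^F$ be the corresponding sub-bialgebras. A further index $n$ denotes the part of depth $n$. Let $\Lambda$ be the Hopf algebra of symmetric functions.

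\begin{lemma}\label{rankone}
For suitable Weil structures, the following hold.
\begin{enumerate}
\item If $c=\{x\}$ is real, then $\mb_c$ and $\mb_c^F$ consist of the divided powers $P_x^n/[n]!$.
\item If $c$ is hyperbolic, then the words in the $P_x$, $x\in c$, are distinct and form $\mb_c$. The words in the $F$-stable $P_x$ form $\mb_c^F$.
\item If $c$ is isotropic, then $\bK_c$ and $\bK_c^F$ are obtained by extension of scalars from $\bigotimes_{x\in c}\Lambda$ and $\bigotimes_{j\in c/F}\Lambda$. Their bases are the products of Schur functions.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is the computation of the cohomology of the flag variety. A word is bar invariant and has coefficients in $\bbn[v,v^{-1}]$. By \eqref{adj} and Theorem \ref{functors}(4), the pairing of two words is a sum over permutations $w$ of terms $v^{e(w)}(wP\mid P')$. Here $P,P'$ are the corresponding external products, and $e(w)$ is the sum of $(\alpha_x,\alpha_y)$ over the inversions of $w$. In the hyperbolic case $e(w)<0$ for $w\ne1$. So the words are orthonormal modulo $v^{-1}$, and (2) follows from \eqref{norm}.

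In the isotropic case $e(w)=0$. By \eqref{norm} and bar invariance, the words have coefficients in $\bbn$. The products and coproducts of basis elements are bounded coefficientwise by those of words, so they have coefficients in $\bbn$ too. By the constant terms of \eqref{hopf}, $\bbz\mb_c$ is a positive self-adjoint Hopf algebra. Its cuspidal basis elements are the $P_x$. Zelevinsky's theorem (\cite[Sections 2 and 3]{Ze}) states that such an algebra is a tensor product of copies of $\Lambda$ with the Schur basis, one for each cuspidal basis element. It also states that the only nontrivial automorphism of $\Lambda$ preserving this basis exchanges the complete functions $h_n$ with the elementary ones. This gives (3) for $\bK_c$.

Let $j$ be an orbit and $x\in j$. If $F^{|j|}$ acted nontrivially on the copy of $\Lambda$ at $x$, it would exchange the two constituents of $P_x^2$. Then $P_x^2=0$ in $\bK^{F^{|j|}}$, although its coproduct contains $2P_x\otimes P_x$. Hence we may identify the copies of $\Lambda$ so that $F$ just permutes them. The set $\mb_c^F$ then consists of the elements
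$$
S_\lambda=\prod_j\prod_{x\in j}s_{\lambda(j)}(x),
$$
where $\lambda$ assigns a partition to each orbit.

Set $H_{j,n}=\prod_{x\in j}h_n(x)\in\mb_c^F$. Its coproduct in $\bK_c$ is multiplicity free. So in $\bK_c^F$ we have $\Delta H_{j,n}=\sum_{a+b=n}u_{a,b}H_{j,a}\otimes H_{j,b}$ with phases $u_{a,b}$. Choose the Weil structures successively so that $u_{1,n-1}=1$. Then all $u_{a,b}=1$ by coassociativity. The constant term of our form is a positive definite Hermitian form on $\bbc\mb_c^F$. By \eqref{hopf}, its values on monomials in the $H_{j,n}$ are determined by these coproducts and the orthonormality of the $H_{j,n}$. The same rules compute the standard inner product on $\bigotimes_j\Lambda$. Hence $h_n(j)\mapsto H_{j,n}$ defines an isometric embedding of bialgebras.

The monomial in the $H_{j,n}$ attached to $\lambda$ is a phase times $S_\lambda$, plus a combination of the $S_\mu$ with $\mu>\lambda$ in the dominance order. This follows from the unitriangularity of the Kostka matrix in $\bK_c$. By Gram-Schmidt orthogonalization, the embedding sends the products of Schur functions to the $S_\lambda$, up to phases. This proves (3).
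\end{proof}

Fix a colour $c$ and set $I_n=\sum_{m\ge n}\bK_{c,m}\bK$. Let $\Delta_m$ be the component of $\Delta$ in $\bK_{c,m}\otimes\bK$. Extend the scalars to $\bbc((v^{-1}))$ when necessary. Let $Z$ be the common kernel of the $\Delta_m$ for $m>0$, and let $\mathcal L$ be the $\bbc[[v^{-1}]]$-span of the basis. The next lemma plays the role of \cite[Section 10.3]{L3}, and the elements $S\,e_c(B')$ in it play the role of Kashiwara's operators (\cite{Ka}).

\begin{lemma}\label{crystal}
\begin{enumerate}
\item $I_n$ is spanned over $\bbz[v,v^{-1}]$ by $\mb\cap I_n$. Let $\varepsilon_c(B)$ be the largest $n$ with $B\in I_n$.
\item There is a bijection $(S,B')\mapsto B$ from $\mb_{c,n}\times\{\varepsilon_c=0\}$ to $\{\varepsilon_c=n\}$ such that $SB'\equiv B$ modulo $I_{n+1}$.
\item $Z$ is a complement of $I_1$. If $e_c$ is the projection to $Z$ along $I_1$, then $S\,e_c(B')\equiv B$ modulo $v^{-1}\mathcal L$.
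\end{enumerate}
The same holds for $\bK^F$ and $\mb^F$ over $\bbc[v,v^{-1}]$, with $B$ multiplied by a phase in the two congruences.
\end{lemma}
\begin{proof}
By Lemma \ref{source}(1), $\bK_{c,m}\otimes\bK$ is orthogonal to all other basis elements of $\bK\otimes\bK$. Hence by \eqref{hopf}, $\Delta_mz=0$ if and only if $(z\mid\bK_{c,m}\bK)=0$. Suppose that $I_1$ is spanned by basis elements in some depth. Its Gram matrix is then the identity modulo $v^{-1}$. So in that depth $Z$ is a complement of $I_1$, and $e_c(B')\equiv B'$ modulo $v^{-1}\mathcal L$ for every basis element $B'\notin I_1$.

We argue by induction on the depth $r$, and for fixed $r$ by descending induction on $n\ge1$. For $n>r$ there is nothing to prove. Let $S\in\mb_{c,n}$, let $B'$ have depth $r-n$ with $\varepsilon_c(B')=0$, and set $z=e_c(B')$. Since $\Delta$ is multiplicative and $z\in Z$, we have $\Delta_n(Sz)=S\otimes z$ and $\Delta_m(Sz)=0$ for $m>n$. Therefore
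$$
(Sz\mid I_{n+1})=0,\qquad(Sz\mid S_1z_1)=(S\otimes z\mid S_1\otimes z_1)
$$
for any second pair $(S_1,z_1)$ of this kind. So the elements $Sz$ are orthonormal modulo $v^{-1}$, and they lie in $\mathcal L$ by \eqref{norm}.

By induction, $I_{n+1}$ is spanned by basis elements. The first equation shows that the coefficients of these basis elements in $Sz$ vanish modulo $v^{-1}$. The other coefficients agree with those of $SB'$, since $Sz-SB'\in I_{n+1}$. They are bar invariant elements of $\bbn[v^{-1}]$, hence lie in $\bbn$, and the sum of their squares is $1$. So there is a basis element $B\notin I_{n+1}$ satisfying both congruences. By orthonormality, distinct pairs give distinct $B$. The elements $SB'$ span $I_n/I_{n+1}$, which completes the induction.

The bijection in (2) commutes with $F$. If $S$ and $B'$ are $F$-stable, then $B$ has multiplicity one in $S*B'$, so its coefficient in $\bK^F$ is a phase. Descending induction on $n$ gives (1) and (2) for $\bK^F$. The computation of $Sz$ above then gives (3).
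\end{proof}

Every $B\ne1$ occurs in a monomial, so $\varepsilon_c(B)>0$ for some $c$. Hence the $\bK_c$ generate $\bK$ over $\bbz[v,v^{-1}]$, and the $\bK_c^F$ generate $\bK^F$ over $\bbc[v,v^{-1}]$.

Let $J$ be the set of $F$-orbits in $X$ which either have one element or have an isotropic dimension vector. For $j\in J$, set $\beta_j=\sum_{x\in j}\alpha_x$. By Lemma \ref{sigma}(2), there is a quiver $\Gamma$ with vertex set $J$, with $p(\beta_j)$ loops at $j$ and with $-(\beta_j,\beta_{j'})$ arrows between distinct $j,j'$. Let $\mathbf f$ be the bialgebra $\bK$ of the quiver $\Gamma$, where the generators are the constant perverse sheaves on the stacks $\fm_j$. No constituent is omitted here, since these sequences have no proper refinements. So $\mathbf f$ is the Grothendieck group of Lusztig's sheaves for the complete flags of $\Gamma$. Its basis of simple perverse sheaves is the \emph{canonical basis}, studied in \cite{L4}, \cite{KS}, \cite{LL} and \cite{Bo}.

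By Lemma \ref{rankone}, both $\bK^F$ and $\mathbf f$ contain the following linearly independent cuspidal elements. For non-isotropic $j$, let $\xi_j$ be the generator. For isotropic $j$ and $l\ge1$, let $\xi_{j,l}$ be the $l$-th power sum in the copy of $\Lambda$ at $j$. These elements generate both algebras over $\bbc[v,v^{-1}]$ once the quantum integers are inverted.

\begin{theorem}\label{canonical}
There is an isomorphism of bialgebras $\phi:\bK^F\to\bbc\otimes\mathbf f$ preserving the elements $\xi_j$ and $\xi_{j,l}$. For suitable Weil structures, it maps $\mb^F$ onto the canonical basis.
\end{theorem}
\begin{proof}
Let $\mathbf F$ be the free $\bbc(v)$-algebra on the symbols $\xi$. It is a bialgebra in which these symbols are cuspidal. Let $N$ and $N'$ be the kernels of its maps to the two algebras over $\bbc(v)$. The linear part of an element of $N$ or $N'$ has a cuspidal and decomposable image, so it vanishes by Lemma \ref{zero}. Suppose that $N=N'$ in degrees below that of $z\in N$. Then the image of $z$ in $\bbc(v)\otimes\mathbf f$ is cuspidal and decomposable, so $z\in N'$. By symmetry and induction, $N=N'$. This defines $\phi$ over $\bbc(v)$.

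Colour $X$ by dimension vectors, and give $J$ the induced colours. By Lemma \ref{rankone}, $\phi$ matches the bases in each colour. These generate the algebras over $\bbc[v,v^{-1}]$. Hence $\phi$ is an isomorphism over this ring and commutes with the bar involutions. It also commutes with the projections $e_c$, which are defined by the graded bialgebra structures.

We show by induction on the depth that $\phi$ sends basis elements to basis elements, up to phases. For each $B\in\mb^F$ of a given positive depth, choose $c$ with $\varepsilon_c(B)>0$, and set $y_B=S\,e_c(B')$ as in Lemma \ref{crystal}. By Nakayama's lemma, the $y_B$ span $\mathcal L$ in this depth. By induction, $\phi(B')$ is a phase times a basis element, which is not killed by $e_c$. So Lemma \ref{crystal} for $\mathbf f$ applies to $\phi(y_B)$. It shows that $\phi(y_B)$ lies in the lattice $\mathcal L'$ of $\mathbf f$, and is congruent to a phase times a basis element. Hence $\phi(\mathcal L)\subseteq\mathcal L'$, and $\phi(B)-ub\in v^{-1}\mathcal L'$ for a phase $u$ and a canonical basis element $b$. This difference is bar invariant and its coefficients are Laurent polynomials, so it is zero. We absorb $u$ in the Weil structure of $B$.
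\end{proof}

\section{Return to tame quivers}

Theorem \ref{cuspidal} does not apply to the proper multiples of an isotropic vector. In this section, we choose generators for which the power sums $\xi_{j,l}$ supply the missing cuspidal functions. By Lemma \ref{sigma}(3), we may assume that $Q$ is extended Dynkin with minimal imaginary root $\delta$.

We recall the structure of the regular modules (see \cite{Ri2}, \cite[Section 2]{He}). If $Q$ is an oriented cycle or the Jordan quiver, we call every module regular. The regular $\mathbb KQ$-modules form an abelian category, closed under extensions, which is the direct sum of tubes $\mathcal T_x$. Here $x\in\mathbb P^1(\mathbb K)$ if $Q$ is acyclic and $x\in\mathbb A^1(\mathbb K)$ otherwise, compatibly with $F$. In the acyclic case, the regular modules are the semistable modules of defect zero. So regularity is an open condition, and a submodule of defect zero of a regular module is regular, as is the quotient.

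Each tube is equivalent to the category of nilpotent representations of a cyclic quiver. The equivalence also identifies the reduced stacks of objects and of flags (see \cite{L2}, \cite{He2}). The simple objects of $\mathcal T_x$ have linearly independent dimension vectors, and their direct sum $R_x$ has dimension vector $\delta$. The tubes over $k$ are indexed by the $F$-orbits $j$, and $R_j=\bigoplus_{x\in j}R_x$ is defined over $k$. The orbit of $R_j^{\oplus l}$ is closed among the regular modules, since this is a semisimple object.

\begin{lemma}\label{tamebasis}
The functions $\chi(\IC(R_j^{\oplus l}))$, where $j$ runs over the $F$-orbits in $\mathbb A^1(\mathbb K)$ and $l|j|=n$, form a basis of $\mh_{n\delta}/\mh_{n\delta}^{dec}$.
\end{lemma}
\begin{proof}
By Theorem \ref{count}(2), it is enough to show that they span. Let $\underline{\dim}M=n\delta$. If $M$ is not regular, or has summands in two tubes, then $M=M_1\oplus M_2$ with $M_1,M_2\ne0$ and $\mathrm{Ext}^1(M_1,M_2)=0$. So $[M]$ is decomposable. In particular, $\chi(\IC(R_j^{\oplus l}))$ is a nonzero multiple of $[R_j^{\oplus l}]$ modulo $\mh^{dec}$.

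Let $M$ lie in the tube $j$. It is determined by the layers of its radical filtration in the tube. Hence the product of the characteristic functions of these layers is a nonzero multiple of $[M]$, plus terms $[L]$ in the same tube with $\sum_s\dim\mathrm{rad}^sL<\sum_s\dim\mathrm{rad}^sM$. This product is decomposable unless $M$ is semisimple in the tube. By induction, $[M]$ is a multiple of $[R_j^{\oplus l}]$ modulo $\mh^{dec}$.

It remains to eliminate the tube $\infty$ when $Q$ is acyclic. The constant function in $\mh_{n\delta}$ is a multiple of a product of divided powers of the $[S_i]$, so it is decomposable. Hence the characteristic function $1_\infty$ of the modules in the tube $\infty$ belongs to our span. Let $\mu(N)$ be the M\"obius number of the lattice of subobjects of $N$ in this tube. It is nonzero exactly when $N$ is semisimple. The identity $\sum_{N\subseteq L}\mu(N)=0$ for $L\ne0$ shows that $1_\infty+\mu(R_\infty^{\oplus n})[R_\infty^{\oplus n}]$ is decomposable. This completes the proof.
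\end{proof}

Apply the lemma for $n=1$ over a field containing $x$. By Corollary \ref{primitive}, the sheaf $P_x=\IC(R_x)$ is primitive for every $x\in\mathbb A^1(\mathbb K)$. Let $X$ consist of these sheaves and the sheaves $\IC(S_i)$ of the simple modules at the vertices without loops.

\begin{lemma}\label{summand}
The sheaf $\IC(R_j^{\oplus l})$ is a constituent of the monomial $A=\prod_{x\in j}P_x^{*l}$.
\end{lemma}
\begin{proof}
Since $A$ is semisimple, we may restrict to the regular modules. There $P_x$ is a shifted constant sheaf on the closed orbit of $R_x$, and only flags of regular modules contribute to $A$. So $A$ is supported on the product over $x\in j$ of the stacks of objects of $\mathcal T_x$ of dimension vector $l\delta$, and it is an external product. We are reduced to the following statement for a cyclic quiver. If $P$ is the sheaf supported at $0$ in dimension vector $(1,\dots,1)$, then the sheaf supported at $0$ is a constituent of $P^{*l}$.

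Apply the Fourier transform reversing all arrows, which commutes with induction (\cite[Section 10.2]{L3}). The statement becomes that the constant sheaf is a constituent of the $l$-th power of the constant sheaf. This power is the direct image of a constant sheaf under a proper map from a smooth stack. The map is surjective, because a general representation of dimension vector $(l,\dots,l)$ is a direct sum of $l$ representations of dimension vector $(1,\dots,1)$. The statement follows from the decomposition theorem.
\end{proof}

\begin{Prop}\label{tame}
For this set $X$, the map $\wh\chi:\bK^F\to\mh$ is surjective.
\end{Prop}
\begin{proof}
Let $0<\beta<\delta$. By Theorems \ref{SVdB} and \ref{count}(1), $\mh_\beta$ is contained in the subalgebra generated by the $[S_i]$, and hence in the image of $\wh\chi$. So $\mb$ has at least $\dim\mh_\beta$ elements on $\fm_\beta$. The indecomposable modules of dimension vector less than $\delta$ are determined by their dimension vectors and are defined over $k$. So $\mathbb E_\beta$ has at most $\dim\mh_\beta$ orbits, all with connected stabilizers. Hence every simple sheaf on $\fm_\beta$ belongs to $\mb$, and every simple sheaf on a product of two such stacks is an external product.

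Let $\mb'\supseteq\mb$ be the set of all constituents of monomials, of any depth. We have shown that the restrictions of the generators are sums of shifts of external products of elements of $\mb'$. By Theorem \ref{functors}(4), the same holds for all iterated restrictions of elements of $\mb'$. By Lemma \ref{source}(2), a source of $B\in\mb'$ is an external product of primitive elements of $\mb'$. A primitive element of $\mb'$ is a generator. Hence $\mb'=\mb$.

By \eqref{T1} and the construction of $\wh B$, all constituents of $\wh B$ now belong to $\mb$. By Proposition \ref{hat}(3) and descending induction on the depth, the image of $\wh\chi$ contains $\chi(B)$ for every $B\in\mb^F$. By Lemma \ref{summand}, it contains the functions of Lemma \ref{tamebasis}. Together with the $[S_i]$, these generate $\mh$.
\end{proof}

\section{The trace map and the categorification of Ringel-Hall algebras}

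Let $Q$ be arbitrary again. We choose the set $X$ as follows. For isotropic $\delta\in\Sigma$, take the sheaves $\IC(R_x)$, $x\in\mathbb A^1(\mathbb K)$, of Section 6 on the support of $\delta$. Let $\alpha\in\Sigma$ be real or hyperbolic. The functions $\chi(\IC(M))$, where $M$ runs over the $kQ$-modules of dimension vector $\alpha$, are triangular with respect to the $[M]$. So they span $\mh_\alpha$. Choose among the sheaves $\IC(M)$ a family whose trace functions form a basis of $\mh_\alpha/\mh_\alpha^{dec}$. These sheaves are primitive by Corollary \ref{primitive}. We can now prove the main theorem.

\begin{theorem}\label{main}
Let $Q$ be a finite quiver and $k$ a finite field. For the set $X$ above, with the Weil structures of Theorem \ref{canonical}, the following hold.
\begin{enumerate}
\item The category $\wh{\mathcal Q}$ is closed under induction and restriction. Lusztig's simple perverse sheaves for the full subquiver on the vertices without loops belong to $\mb^F$ and satisfy $\wh B=B$.
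\item The trace map induces an isomorphism of bialgebras
$$
\wh\chi:\bK^F/(v-v_q)\longrightarrow\mh.
$$
Hence the functions $\chi(\wh B)$, $B\in\mb^F$, form a basis of the whole Ringel-Hall algebra.
\item This basis is the specialization of the canonical basis of $\mathbf f$. Its structure constants for the multiplication and the comultiplication are values at $v_q$ of elements of $\bbn[v,v^{-1}]$.
\item The functions $\chi(B)$, $B\in\mb^F$, also form a basis of $\mh$, and
$$
\chi(B)\in\chi(\wh B)+\sum_{B'\in\mb^F,\ \dep B'>\dep B}\bbc\,\chi(\wh{B'}).
$$
\end{enumerate}
\end{theorem}
\begin{proof}
(1) The first assertion is Proposition \ref{closed}. Lusztig's sheaves are the constituents of the monomials in the $\IC(S_i)$. Their depth $r$ is the total dimension, so $\mathcal C^r$ is the whole category and $\wh B=B$. They are $F$-stable by Lemmas \ref{rankone}(1) and \ref{crystal}(2).

(2) The images of $\xi_j$ and $\xi_{j,l}$ are cuspidal functions. We claim that they form a basis $\Xi$ of the cuspidal functions. By Theorem \ref{count}(1), there are two kinds of degrees to consider. In a real or hyperbolic degree $\alpha\in\Sigma$, the claim follows from Theorem \ref{cuspidal}(3) and the choice of $X$. In a degree $n\delta$, Proposition \ref{tame} shows that the images of the $\xi_{j,l}$ with $l|j|=n$ span $\mh_{n\delta}/\mh^{dec}_{n\delta}$. Their number is $\dim\mh_{n\delta}^{cusp}$ by Theorem \ref{count}(2). This proves the claim.

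In any of our bialgebras, the relations of Theorem \ref{SVdB} evaluated on cuspidal elements of the given degrees are again cuspidal. This is immediate for the commutators, and for the Serre relations it is the computation of \cite[Lemma 4.10]{Ja}. They are also decomposable. So by Lemma \ref{zero} they hold in $\bK^F$, with $v$ in place of $v_q$. By Theorem \ref{SVdB}, there is an algebra homomorphism $\psi:\mh\to\bK^F/(v-v_q)$ which sends $\Xi$ back to the elements $\xi_j$ and $\xi_{j,l}$. It is surjective, since no quantum integer vanishes at $v_q$. As $\wh\chi\psi$ is the identity, both maps are isomorphisms.

(3) This follows from (2) and Theorem \ref{canonical}.

(4) Fix a dimension vector $\gamma$ and an integer $r$. Let $W\subseteq\mh_\gamma$ be spanned by the trace functions of all simple Weil sheaves $C$ of depth greater than $r$, whether or not they belong to $\mb$. By Proposition \ref{hat}(3), $W$ contains $\chi(\wh B)$ whenever $\dep B>r$.

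Now let $B\in\mb^F$ with $\dep B\le r$, and let $(\bb,P)$ be a source of $C$. By the projection formula, $H_c^*(\wh B\otimes\Ind^\gamma_\bb P)$ is a shift of $H_c^*(\Res^\gamma_\bb\wh B\otimes P)=0$. Hence $H_c^*(\fm_\gamma,\wh B\otimes C)=0$. For a bounded mixed complex on $\fm_\gamma$, the sum of the absolute values of the Frobenius eigenvalues on $H^*_c$ converges, and the Lefschetz trace formula holds (\cite{Su1}). Since $\wh B$ is moderate, this sum for $\pH^{-n}\wh B\otimes C$ is $O(n^cq^{-n/2})$. So the trace formula passes from the truncations to $\wh B\otimes C$, and gives
$$
\sum_{[M]}\frac{\chi(\wh B)(M)\,\chi(C)(M)}{|\mathrm{Aut}\,M|}=0.
$$
Thus $W$ is orthogonal to all $\chi(\wh B)$ with $\dep B\le r$. Green's pairing is nondegenerate, so by (2) and a count of dimensions, $W$ is spanned by the $\chi(\wh B)$ with $\dep B>r$. Finally, if $\dep B=r$, then $\chi(B)-\chi(\wh B)\in W$. This completes the proof.
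\end{proof}

There is also a generic form which involves no choice. Let $X_{all}$ be the set of all primitive sheaves on the stacks $\fm_\alpha$, $\alpha\in\Sigma$. The category $\wh{\mathcal Q}(X_{all})$ depends only on $Q$ and $\mathbb K$, and it contains the category of Theorem \ref{main} for every finite subfield of $\mathbb K$. Proposition \ref{closed}, Theorem \ref{canonical} and Theorem \ref{main} give the following corollary.

\begin{Cor}
The category $\wh{\mathcal Q}(X_{all})$ is closed under induction and restriction. For every finite subfield $k\subset\mathbb K$, the corresponding bialgebra $\bK^F$ with its basis is isomorphic to a bialgebra $\bbc\otimes\mathbf f$ with its canonical basis. The trace map sends it onto the Ringel-Hall algebra of $Q$ over $k$. At $v=v_q$, this map has a section which is a homomorphism of bialgebras and whose image is spanned by a part of the basis.
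\end{Cor}

\end{document}
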